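\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\F}{\mathbb{F}_p}

\begin{document}

\baselineskip 15pt

\title{A sum-product estimate in $\mathbb{F}_p$ with exponent $523/390$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime and let $A\subset\mathbb{F}_p$ satisfy
$1<|A|\le p^{0.165}.$ We prove that
$$
\max\{|A+A|,|AA|\}\gg \frac{|A|^{523/390}}{(\log|A|)^{O(1)}}.
$$
The exponent $523/390=1.34102\ldots$ is larger than $4/3$ and
improves the exponent $49/38-\varepsilon$ of Lewko. The same estimate
follows for finite subsets of any field of characteristic zero.
\end{abstract}

\section{Introduction}

For a prime $p$ and a set $A\subset\F$ put
$$
A+A=\{a+b:\,a,b\in A\},\qquad AA=\{ab:\,a,b\in A\}.
$$
The sum-product problem in $\F,$ which goes back to Bourgain, Katz
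and Tao~\cite{BKT}, asks for the largest $\alpha$ such that
\begin{equation}
\label{eqn:sp} \max\{|A+A|,|AA|\}\ge |A|^{\alpha-o(1)}
\end{equation}
whenever $|A|$ is at most a suitable power of $p.$ The first explicit
value, $\alpha=15/14,$ is due to Garaev~\cite{Gar}. Refinements of
his method led to $12/11$ (Rudnev~\cite{Rud}). Incidence geometry
then gave $6/5$ (Roche-Newton, Rudnev and Shkredov~\cite{RRS}),
$11/9$ (Rudnev, Shakan and Shkredov~\cite{RSS}) and $5/4$ (Mohammadi
and Stevens~\cite{MS}). Recently Lewko~\cite{Lew} and, independently,
Miao and Xie~\cite{MX} proved a Szemer\'edi--Trotter theorem in
$\F^2.$ Lewko deduced~\eqref{eqn:sp} with
$\alpha=49/38=1.2894\ldots$ for $|A|\le p^{1/3}.$ We obtain a larger
exponent in a shorter range.

\begin{theorem}
\label{thm:main} Let $A\subset\F$ and $1<|A|\le p^{0.165}.$ Then
$$
\max\{|A+A|,|AA|\}\gg \frac{|A|^{523/390}}{(\log|A|)^{O(1)}},
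$$
where the implied constants are absolute.
\end{theorem}

Note that $523/390=4/3+1/130.$ For real numbers the exponent $4/3$ is
due to Solymosi~\cite{Sol}, and it was first exceeded by Konyagin and
Shkredov~\cite{KS}. After several further improvements, Jia and
Shen~\cite{JS} reached $1.338794.$ These arguments use the ordering
of the real line. Ours does not, and it improves their bound as well.

\begin{theorem}
\label{thm:zero} The estimate of Theorem~\ref{thm:main} holds for
every finite subset $A,$ with $|A|>1,$ of a field of characteristic
zero.
\end{theorem}

As in~\cite{Sol}, we cover $A\times A$ by lines through the origin.
As in~\cite{KS}, we show that if the exponent is close to $4/3,$ then
the sets $A\cap\lambda^{-1}A$ are additively structured, and we
deduce that $AA$ is large. Instead of comparing neighbouring lines,
we apply Lewko's theorem both to sets and to the Fourier transforms
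of functions that majorize them. Incidence bounds were applied to
large Fourier coefficients earlier by Shkredov~\cite{Shk}.

The optimal form of Theorem~\ref{thm:main} remains open. Bloom,
Sawin, Schildkraut and Zhelezov~\cite{BSSZ} showed that $\alpha=2$ is
impossible. Garaev~\cite{Gar2} proved the lower bound
$\gg(p|A|)^{1/2}$ for $|A|>p^{2/3},$ and constructed sets of any
given size with $\max\{|A+A|,|AA|\}\ll(p|A|)^{1/2}.$ Thus the most
one can hope for in the whole range $|A|\le p^{1/2}$ is $\alpha=3/2.$
We fall short of this in both the exponent and the range. Our
restriction on $|A|$ comes mainly from Lemma~\ref{lem:coll}.

We use the following notation. For functions on $\F$ or $\F^2,$ the
norms $\|f\|_q,$ the inner product $\langle f,g\rangle$ and the
additive convolution $f*g$ are taken with the counting measure. We
write $\tilde f(x)=f(-x)$ and $(f\otimes f)(x,y)=f(x)f(y).$ For $f$
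on $\F$ let
$$
\widehat f(\xi)=\sum_x f(x)e^{-2\pi i\xi x/p},\qquad
[f]_q=\Bigl(\frac1p\sum_\xi|\widehat f(\xi)|^q\Bigr)^{1/q}.
$$
Then $[f]_q$ is non-decreasing in $q,$ and
$$
\|f\|_\infty\le[f]_1,\quad \|f\|_3\le[f]_{3/2},\quad \|f\|_2=[f]_2,
\quad |\langle f,g\rangle|\le[f]_q\,[g]_{q/(q-1)}.
$$
For a function $f$ and $\lambda\in\F^*$ we put
$$
f_\lambda(x)=f(x)f(\lambda x)\quad(x\ne0),\qquad f_\lambda(0)=0.
$$
For $X,Y\subset\F^*$ let $r_{XY}(z)$ and $r_{X/Y}(z)$ be the numbers
of pairs $(x,y)\in X\times Y$ with $xy=z$ and with $x/y=z.$ Finally,
$$
E^\times(X)=\sum_z r_{XX}(z)^2=\sum_{\lambda\ne0}|X\cap\lambda X|^2,
\qquad E_4^+(X)=\|1_X*1_{-X}\|_4^4 .
$$

\section{Lemmas}

In this section $N$ is a large integer, and $M$ and $p$ satisfy
\begin{equation}
\label{eqn:standing} N\le M\le N^{523/390},\qquad p\ge N^{6.06}.
\end{equation}
In particular $p\ge M^{9/2}.$ We write $U\lesssim V$ for
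$U\ll V(\log N)^{O(1)}.$ The first lemma is~\cite[Theorem 1]{Lew}.

\begin{lemma}
\label{lem:ST} The number of incidences between $m$ points and $n$
lines in $\F^2$ is $O\bigl((mn)^{2/3}+m+n+mn/p\bigr).$
\end{lemma}

Hence, given $m\le p$ points and $k\ge2,$ there are
$O(m^2/k^3+m/k)$ lines containing at least $k$ of the points (for
bounded $k$ one counts pairs of points). So, if each line $\ell$ of
some family contains $k(\ell)$ of the points, where
$2\le k(\ell)\le L,$ then
\begin{equation}
\label{eqn:triples} \sum_\ell k(\ell)^3\ll m^2\log(2m)+mL^2.
\end{equation}
The same holds with points and lines interchanged.

We also need weighted versions. Let $N\le r\le N^2$ and let
$R\subset\F^*$ with $|R|\le r.$ For a function $G$ on $\F^2$ put
$$
\pi_\lambda G(z)=\sum_{x+\lambda y=z}G(x,y),\qquad
\Delta_\lambda G(z)=\pi_\lambda G(z)-\frac1p\sum_{x,y}G(x,y),
$$
and let $\kappa_{ij}=\min\{\log r,\,r2^{-|i-j|}\}.$

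\begin{lemma}
\label{lem:block} Let $|G|\le1$ and let $G$ be supported on
$X\times Y,$ where $|X|\le2^i,$ $|Y|\le2^j$ and $m=2^{i+j}\ge r.$
Then for $s\in\{3,4,6\}$ we have
$$
\sum_{\lambda\in R}\|\Delta_\lambda G\|_{s/(s-2)}^s\ll
\kappa_{ij}m^{s-1}.
$$
\end{lemma}

\begin{proof}
We have $\|\Delta_\lambda G\|_1\le2m$ and, by H\"older's inequality,
$$
\|\Delta_\lambda G\|_{s/(s-2)}^s\le
\|\Delta_\lambda G\|_1^{s-3}\|\Delta_\lambda G\|_3^3.
$$
So we may assume that $s=3.$ Since
$|\Delta_\lambda G|\le2\min\{2^i,2^j\}\le2m^{1/2},$ the sum is
$O(r2^{-|i-j|}m^2).$

Now let $n$ be the number of pairs $(\lambda,z)$ with
$|\Delta_\lambda G(z)|\ge k.$ By Lemma~\ref{lem:ST},
$kn\ll(mn)^{2/3}+m+n+mn/p.$ Parseval's identity gives
$\sum_\lambda\|\Delta_\lambda G\|_2^2\le pm,$ and so
$kn\le(pmn)^{1/2},$ as in~\cite{Vinh}. The smaller of $mn/p$ and
$(pmn)^{1/2}$ is at most $(mn)^{2/3}.$ Therefore $n\ll m^2/k^3$ for
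$c_0\le k\le2m^{1/2},$ where $c_0$ is a large constant. The values
$|\Delta_\lambda G|\le c_0(m/r)^{1/2}$ contribute $O(m^2)$ to the
sum, and so does each of the remaining $O(\log r)$ dyadic ranges.
\end{proof}

Given a function $\phi$ on $\F,$ order $\F$ so that $|\phi|$ does not
increase. Let $I_i$ be the set of elements whose position lies in
$[2^i,2^{i+1}),$ and let $c_i$ be the maximum of $|\phi|$ on $I_i.$
For $1\le q\le2$ the numbers $a_i=2^{i/q}c_i$ satisfy
$\sum a_i^q\le3\|\phi\|_q^q.$ Hence, for $s\in\{3,4,6\},$
\begin{equation}
\label{eqn:schur} \sum_{i,j}a_ia_j\kappa_{ij}^{1/s}\lesssim\sum_i
a_i^2\ll\|\phi\|_q^2.
\end{equation}
Let $\Gamma$ be the union of the blocks $I_i\times I_j$ with
$2^{i+j}<r,$ so that $|\Gamma|\lesssim r.$ Write
$\phi\otimes\phi=G'+G'',$ where $G''$ is the restriction to $\Gamma.$
Lemma~\ref{lem:block}, the triangle inequality and~\eqref{eqn:schur}
give
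\begin{equation}
\label{eqn:G1} \sum_{\lambda\in R}\|\Delta_\lambda G'\|_{s/(s-2)}^s
\lesssim\|\phi\|_{s/(s-1)}^{2s}.
\end{equation}
The lines $x+\lambda y=z,$ $\lambda\in R,$ through a given point of
$\Gamma$ have at most $r+|\Gamma|$ incidences with $\Gamma.$ Applying
H\"older's inequality on each line, we get
\begin{equation}
\label{eqn:G2} \sum_{\lambda\in R}\|\pi_\lambda G''\|_q^q\lesssim
r\|G''\|_q^q\qquad(1\le q\le2).
\end{equation}

\begin{lemma}
\label{lem:phys} Let $|R|\le M,$ $0\le w\le1/M$ and $\|w\|_1\le1.$
Then
$$
\sum_{\lambda\in R}\|\pi_\lambda(w\otimes w)\|_3^3\lesssim
\|w\|_{3/2}^6+M^{-3}.
$$
\end{lemma}

\begin{proof}
Take $\phi=w,$ $r=M,$ and use~\eqref{eqn:G1} with $s=3.$ The mean
value of $\pi_\lambda G'$ contributes $O(M/p^2).$ Also
$\pi_\lambda G''\lesssim M^{-1},$ while
$\sum_\lambda\|\pi_\lambda G''\|_2^2\lesssim M^{-2}$
by~\eqref{eqn:G2}.
\end{proof}

Next we take $\phi=\widehat w$ for a real function $w.$ Then
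$\widehat{w_\lambda}=p^{-1}\Delta_\lambda(\phi\otimes\phi).$ Thus
$w_\lambda=w_\lambda'+w_\lambda'',$ where $w_\lambda'$ and
$w_\lambda''$ have the Fourier transforms $p^{-1}\Delta_\lambda G'$
and $p^{-1}\Delta_\lambda G''.$

\begin{lemma}
\label{lem:four} The following hold, the sums being over
$\lambda\in R.$

{\rm(a)} $\sum[w_\lambda']_3^3\lesssim[w]_{3/2}^6$ and
$\sum[w_\lambda']_{3/2}^6\lesssim[w]_{6/5}^{12}.$ Moreover,
$$
\|w_\lambda''\|_\infty\lesssim(r/p^2)^{1/3}[w]_{3/2}^2,\qquad
[w_\lambda'']_{3/2}\lesssim rp^{-5/3}\|w\|_1^2.
$$

{\rm(b)} If $\widehat w\ge0,$ then the Fourier transform of
$w_\lambda'$ is real and at least $-w(0)^2.$

{\rm(c)} If $[w]_{3/2}=1,$ then
$\sum[w_\lambda'']_q^q\lesssim rp^{q/3-1}$ for $3/2\le q\le2,$ and
there are functions $w_\lambda^*$ with
$$
\|w_\lambda^*\|_1\lesssim r^{1/2},\qquad
\sum\|w_\lambda'-w_\lambda^*\|_2^2\lesssim1.
$$
\end{lemma}

\begin{proof}
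The first two bounds in (a) are~\eqref{eqn:G1} with $s=3$ and $s=6.$
The other two follow from $\|w_\lambda''\|_\infty\le p^{-2}\|G''\|_1$
and $[w_\lambda'']_{3/2}\le2p^{-5/3}\|G''\|_1.$ In (b) we have
$G'\ge0$ and $p^{-2}\|G'\|_1\le w(0)^2.$ The first bound in (c)
follows from~\eqref{eqn:G2}, since
$\|G''\|_q\le\|\phi\|_{3/2}^2=p^{4/3}.$

Let $w_\lambda^*$ be the part of $w_\lambda'$ coming from the blocks
with $2^{i+j}\ge p^2/r^3.$ There are $O(\log^2r)$ such blocks, because
$2^i,2^j\le p.$ The function $w^{(i)}$ with Fourier transform
$\phi1_{I_i}$ has $\|w^{(i)}\|_2\ll(p/2^i)^{1/6}.$ The block
$I_i\times I_j$ contributes $w^{(i)}(x)w^{(j)}(\lambda x)$ for
$x\ne0,$ and zero for $x=0.$ By the Cauchy--Schwarz inequality,
$\|w_\lambda^*\|_1\lesssim r^{1/2}.$

To the other blocks we apply Lemma~\ref{lem:block} with $s=4.$ With
$a_i=2^{2i/3}c_i$ we obtain from~\eqref{eqn:schur} that
$$
\Bigl(\sum\|w_\lambda'-w_\lambda^*\|_2^4\Bigr)^{1/4}\ll
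p^{-3/2}\Bigl(\frac{p^2}{r^3}\Bigr)^{1/12}
\sum_{i,j}a_ia_j\kappa_{ij}^{1/4}\lesssim r^{-1/4}.
$$
Another use of the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}
\label{lem:coll} Let $X,R\subset\F^*$ with $|X|\le N$ and $|R|\le M.$
Let $h,f\ge1_X$ and $\psi=f*\tilde f.$ Then
$$
\sum_{\lambda\in R}\ \sum_{x,y\in X\cap\lambda^{-1}X}\psi_\lambda(x-y)
\lesssim[h]_{3/2}^4[f]_3^4.
$$
\end{lemma}

\begin{proof}
Rescale $h$ and $f$ so that $[h]_{3/2}=[f]_3=1,$ and let $c$ be the
factor by which $h$ is multiplied. Then $[\psi]_{3/2}=1$ and
$\psi(0)\le1.$ For $\lambda\in R$ put
$a=c^21_{X\cap\lambda^{-1}X}.$ We have to show that
$\sum_\lambda\langle\psi_\lambda*a,a\rangle\lesssim1.$

Since $a\le h_\lambda$ and $\|h_\lambda\|_{3/2}\le\|h\|_3^2\le1,$ we
have $\|a\|_1\le N^{1/3}.$ Apply Lemma~\ref{lem:four} with $r=M$ to
$h$ and to $\psi,$ and put
$$
v=\max\bigl\{a,\min\{h_\lambda,|h_\lambda^*|\}\bigr\},\qquad
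e=h_\lambda'-v.
$$
Then $a\le v\le h_\lambda$ and $\|v\|_1\lesssim M^{1/2}.$ Also
$h_\lambda-v\le|h_\lambda-h_\lambda^*|,$ so that
$|e|\le2|h_\lambda''|+|h_\lambda'-h_\lambda^*|$ and
$\sum_\lambda\|e\|_2^2\lesssim1.$ By Lemma~\ref{lem:four}(b),
$$
\operatorname{Re}\langle\psi_\lambda'*(2h_\lambda'-v),v\rangle=
\langle\psi_\lambda'*h_\lambda',h_\lambda'\rangle-
\langle\psi_\lambda'*e,e\rangle\le
[\psi_\lambda']_3[h_\lambda']_3^2+\|e\|_2^2.
$$
The sum of the right hand side over $\lambda$ is $\lesssim1.$ Next,
$$
\psi_\lambda*(2h_\lambda-v)-\psi_\lambda'*(2h_\lambda'-v)=
2\psi_\lambda'*h_\lambda''+\psi_\lambda''*(2h_\lambda-v).
$$
In absolute value this function is everywhere at most
$$
2[\psi_\lambda']_3[h_\lambda'']_{3/2}+
2\|\psi_\lambda''\|_3\|h_\lambda\|_{3/2}\lesssim
[h_\lambda'']_{3/2}+[\psi_\lambda'']_{3/2}.
$$
By Lemma~\ref{lem:four}(c), the sum of the last expression over
$\lambda$ is $\lesssim Mp^{-1/3}.$ As $\psi_\lambda\ge0,$ we conclude
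that
$$
\sum_\lambda\langle\psi_\lambda*a,a\rangle\le
\sum_\lambda\langle\psi_\lambda*(2h_\lambda-v),v\rangle\lesssim
1+M^{3/2}p^{-1/3}\le2.
$$
\end{proof}

Majorants are supplied by the following form of Lozanovskii's
factorization argument~\cite{Loz}.

\begin{lemma}
\label{lem:loz} Let $\mathcal C$ be a compact convex set of functions
$\F\to[0,1]$ containing the indicator of every point, and let
$X_0\subset\F$ be non-empty. Then there are $X\subset X_0,$ $c>0$ and
$g\in\mathcal C$ such that $|X|\gg|X_0|/\log(2|X_0|),$ $g\ge c1_X$
and
\begin{equation}
\label{eqn:loz} \langle1_X,g_1\rangle\le2c|X_0|\quad\text{for all }
g_1\in\mathcal C.
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ maximize $\prod_{x\in X_0}g(x).$ Differentiating along the
segment from $g$ to $g_1,$ we get $\sum_{x\in X_0}g_1(x)/g(x)\le|X_0|.$
In particular $1/|X_0|\le g\le1$ on $X_0.$ Take the largest of the
dyadic level sets $X=\{x\in X_0:\,c\le g(x)<2c\}.$
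\end{proof}

Part (d) of the next lemma is Elekes' argument~\cite{El}, in a form
close to Shakan's decomposition~\cite{Sha}; see also~\cite{Bl,Lew}.
The count of collinear triples in part (c) is as in~\cite{RS,JS}.

\begin{lemma}
\label{lem:reg} Every non-empty $X_0\subset\F^*$ with $|X_0|\le N$
has a subset $X$ with $|X|\gtrsim|X_0|$ and the following properties.

{\rm(a)} There are $h,f\ge1_X$ with $[h]_{3/2}[f]_3\lesssim|X|.$

{\rm(b)} Put $\gamma=|X|/[1_X]_6.$ Then
$E^\times(X)\lesssim\gamma^4[h]_{3/2}^4$ for every $h\ge1_X.$
Moreover, there is $g\ge1_X$ with
$\sum_{\lambda\in X/X}[g_\lambda]_{3/2}^6\lesssim\gamma^{12}.$

{\rm(c)} $E^\times(X)E_4^+(X)\lesssim|X|^7.$

{\rm(d)} If $U\subset\F,$ $W\subset\F^*$ and $|W|\le M,$ then
$$
\|1_U*1_{-X}\|_3^3\ \|r_{WX}\|_3^3\lesssim|X|^3|U|^2|W|^2.
$$
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:loz} four times in succession. Each argument
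below uses only $g\ge c1_X$ and~\eqref{eqn:loz}, and so remains valid
when $X$ is later replaced by a subset of size $\gtrsim|X|.$

(a) Let $\mathcal C=\{g\ge0:\,[g]_{3/2}\le1\}$ and $h=g/c.$ The
convex sets of real functions $\{f\ge1_X\}$ and
$\{[f]_3\le2c|X_0|\}$ intersect. Indeed, a functional strictly
separating them would be given by a non-negative function
contradicting~\eqref{eqn:loz}.

(b) Let $\mathcal C=\{g\ge0:\,[g]_{6/5}\le1,\ \|g\|_1\le N^{5/2}\}.$
For $\mu=1_X/|X|$ we have $[\mu]_6\ge N^{-1/2},$ so the function
$\mu*\mu*\mu*\tilde\mu*\tilde\mu/[\mu]_6^5$ lies in $\mathcal C.$
Hence~\eqref{eqn:loz} gives $c^{-1}\lesssim\gamma.$ Apply
Lemma~\ref{lem:four}(a) with $R=X/X$ and $r=N^2.$ Since
$[g_\lambda'']_{3/2}\lesssim N^{-3},$ we get
$\sum[g_\lambda]_{3/2}^6\lesssim1,$ and $g/c$ is the required
majorant. Further,
$\|g\|_2^2\le[g]_{6/5}^{6/5}\|g\|_1^{4/5}\le N^2.$ So, for $h\ge1_X,$
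\begin{align*}
c^2|X\cap\lambda^{-1}X|\le\langle h_\lambda,g_\lambda\rangle
&\le[h_\lambda']_3[g_\lambda]_{3/2}+\|h_\lambda''\|_\infty\|g\|_2^2\\
&\lesssim[h_\lambda']_3[g_\lambda]_{3/2}+N^{-4/3}[h]_{3/2}^2.
\end{align*}
Squaring, summing over $\lambda\in X/X$ and using H\"older's
inequality, we obtain $c^4E^\times(X)\lesssim[h]_{3/2}^4.$

(c) Let $\mathcal C$ be the convex hull of the functions
$m^{-3/4}1_U*1_V$ with $1\le m=|U||V|\le N^3.$ For $\phi=1_U*1_V,$
the sum $\sum_x\phi_\lambda(x)$ counts the pairs of distinct points
$(-v,-u')\in(-V)\times(-U)$ and $(u,v')\in U\times V$ that span a line
of slope $\lambda.$ Such a line contains at most $2m^{1/2}$ points of
the two grids. The Cauchy--Schwarz inequality over the first point
and~\eqref{eqn:triples} give
$$
\sum_{\lambda\ne0}\Bigl(\sum_x\phi_\lambda(x)\Bigr)^2\lesssim m^3.
$$
The fourth root of the left hand side is a seminorm of $\phi,$ being
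an $L^4$ norm of its multiplicative character sums. Hence
$c^4E^\times(X)\lesssim1.$ Now take $U=X$ and a set $V$ on which
$1_X*1_{-X}\ge k,$ with $k^4|V|\gtrsim E_4^+(X).$
Then~\eqref{eqn:loz} gives $E_4^+(X)\lesssim c^4|X|^7.$

(d) Let $\mathcal C$ be the convex hull of all the functions
$(|U||V|)^{-2/3}1_U*1_V.$ Let $Z\subset WX$ and
$H=|U||V||W||Z|,$ so that $H\le p^3.$ We claim that the equation
$$
z/y=u+v,\qquad z\in Z,\ y\in W,\ u\in U,\ v\in V,
$$
has $O(H^{2/3})$ solutions. If one of the four sets has more than
$H^{1/3}$ elements, this holds because any three variables determine
the fourth. Otherwise it follows from Lemma~\ref{lem:ST} for the
points $(z,u)$ and the lines indexed by $(y,v).$ Taking
$Z=\{r_{WX}\ge k\}$ we deduce that $ck|Z|\ll(|Z||W|)^{2/3},$ and so
$c^3\|r_{WX}\|_3^3\lesssim|W|^2.$ On the other
hand,~\eqref{eqn:loz}, with $-V$ a suitable level set of
$1_U*1_{-X},$ gives $\|1_U*1_{-X}\|_3^3\lesssim c^3|X|^3|U|^2.$
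\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Put $N=|A|$ and $M=\max\{|A+A|,|AA|\}.$ We may assume that $N$ is
large and that~\eqref{eqn:standing} holds. Let
$B\subset A\setminus\{0\}$ be given by Lemma~\ref{lem:reg}, together
with the functions $h,f$ of part (a) and $g$ of part (b). Put
$$
P=B\times B,\quad S=B+B,\quad \Pi=BB,\quad \mu=1_B/|B|,\quad
\psi=f*\tilde f.
$$
Let $S'$ be the set where $\mu*\mu\ge1/(4M).$ Define $u,$ $w$ and $T$
by
$$
u=1_{S'}/M,\qquad w=u*\tilde\mu,\qquad \|w\|_{3/2}^3=(MT)^{-1}.
$$
As $\|w\|_1\le1,$ H\"older's inequality gives
$\|w\|_2^2\ge(MT)^{-1}$ and $\|w\|_3^3\ge(MT)^{-2}.$ From
$u\le4\mu*\mu$ and from Lemma~\ref{lem:reg}(d) with $U=S'$ we get
\begin{equation}
\label{eqn:T} [\mu]_6^6\gg(MT)^{-1},\qquad \|r_{WB}\|_3^3\lesssim
MT^2|W|^2\quad(|W|\le M).
\end{equation}

We now choose the lines through the origin. At most a quarter of the
pairs in $B\times B$ have their sum outside $S'.$ So the set $C$ of
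$x\in B$ with $|(x+B)\cap S'|\ge|B|/2$ has at least $|B|/2$ elements.
We regularize it as in~\cite{RS,Xue}. The numbers
$d(x)=\sum_{y\in C}|C\cap(x/y)C|,$ $x\in C,$ have sum $E^\times(C).$
Delete the $x$ with $d(x)>100(\log N)E^\times(C)/|C|,$ and repeat
this with the new set. Stop after the first step at which the energy
drops by a factor of at most two. There are at most $3\log_2N+1$
steps, so the final set $C$ satisfies $|C|\gg|B|$ and
$d(x)\lesssim E^\times(C)/N$ for all $x\in C.$

Choose $t$ and a set $R$ of $n$ elements $\lambda$ with
$t\le|C\cap\lambda^{-1}C|<2t$ such that
$$
nt^2\gtrsim E^\times(C)\gtrsim N^4/M.
$$
Since $nt\le N^2$ and $t\le N,$ we have $N^2/M\lesssim n\lesssim M.$
Let $X_\lambda\subset C\cap\lambda^{-1}C$ be given by
Lemma~\ref{lem:reg}, and put
$$
P_\lambda=\{(x,\lambda x):\,x\in X_\lambda\}\subset P.
$$
Below we pass to subsets of $R$ of size $\gtrsim n,$ keeping the
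notation $R$ and $n.$ First, we may assume that $n\le M$ and that,
for some $F,$
\begin{equation}
\label{eqn:F} Ft^2\le E^\times(X_\lambda)<2Ft^2\qquad(\lambda\in R).
\end{equation}
Let $\sigma_\lambda=\pi_{-1/\lambda}$ denote summation over the lines
of slope $\lambda.$ Lemma~\ref{lem:coll} gives
$\sum_\lambda\|1_P*1_{P_\lambda}\|_2^2\lesssim N^4,$ since the
diagonal terms contribute at most $N^4.$ We also have the bounds of
Lemmas~\ref{lem:phys},~\ref{lem:four}(a) (with $r=M$)
and~\ref{lem:reg}(b). Discarding at most half of $R,$ we may therefore
assume that every $\lambda\in R$ satisfies
\begin{gather}
\label{eqn:good1} \|1_P*1_{P_\lambda}\|_2^2\lesssim N^4/n,\qquad
\|\sigma_\lambda1_{S\times S}\|_3^3\lesssim M^4/n,\\
\label{eqn:good2} \|\sigma_\lambda(w\otimes w)\|_3^3\lesssim
\bigl((MT)^{-2}+M^{-3}\bigr)/n,\\
\label{eqn:good3} [\psi_\lambda']_3^3\lesssim[f]_3^{12}/n,\qquad
[g_\lambda]_{3/2}^6\lesssim(MT)^2/n.
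\end{gather}
From now on $R$ is fixed. Put
$$
\rho=\frac{M^2}{nt^2},\qquad D=\frac{N^2}{nt}\ge1.
$$
As $1_P*1_{P_\lambda}$ is supported on $S\times S,$ the first bound
in~\eqref{eqn:good1} shows that $\rho\gtrsim1.$ Thus
\begin{equation}
\label{eqn:rho} 1\lesssim\rho\lesssim M^3/N^4\le N^{3/130}.
\end{equation}

Our first aim is the inequality
\begin{equation}
\label{eqn:mult} N^{11/6}\lesssim M\rho^{5/3}FT^3D^{2/3}.
\end{equation}
Its proof develops the third and fourth moment arguments
of~\cite{SS,RSS}. Let $\Sigma=\sum_{\lambda\in R}|X_\lambda B|.$ The
Katz--Koester inclusion $X_\lambda B\subset\Pi\cap\lambda^{-1}\Pi$
(see~\cite{KK}) and~\eqref{eqn:T} give
\begin{equation}
\label{eqn:Sigma} t\Sigma\le\|r_{\Pi B}\|_2^2\le
(NM)^{1/2}\|r_{\Pi B}\|_3^{3/2}\lesssim N^{1/2}M^2T.
\end{equation}
There are $\gtrsim n^2t^2$ quadruples $(\lambda,\tau,x,y)$ with
$\lambda,\tau\in R,$ $x\in X_\lambda$ and $y\in X_\tau.$ Each $y$ lies
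in at most $d(y)/t\lesssim nt/N$ of the sets $X_\tau.$ So
$\lesssim V\Sigma nt/N$ of the quadruples have
$r_{X_\lambda B}(xy)<V.$ Hence, for some $V\gtrsim ntN/\Sigma,$ at
least half of them have $r_{X_\lambda B}(xy)\ge V.$ Since
$$
\|r_{X_\lambda X_\tau}\|_2^2\le
E^\times(X_\lambda)^{1/2}E^\times(X_\tau)^{1/2}\le2Ft^2,
$$
these quadruples produce $\gtrsim n^2t^2/F$ distinct triples
$(\lambda,\tau,s)$ with $s=xy.$ For such a triple, $\tau s$ and
$\lambda\tau s$ lie in $\Pi.$ Each representation $s=ab$ with
$a\in X_\lambda$ and $b\in B$ gives the equalities
$$
\tau b=\frac{\tau s}{a}=\frac{\lambda\tau s}{\lambda a},
$$
whose entries determine the triple and the representation. By
H\"older's inequality and~\eqref{eqn:T} with $W=R$ and $W=\Pi^{-1},$
$$
\frac{Vn^2t^2}{F}\lesssim\sum_z r_{RB}(z)\,r_{\Pi/B}(z)^2\lesssim
T^2n^{2/3}M^{7/3}.
$$
Together with~\eqref{eqn:Sigma} this yields
$n^{7/3}t^4N^{1/2}\lesssim FT^3M^{13/3}.$ Substituting
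$n^2t^4=M^4/\rho^2$ and $n=\rho N^4/(DM)^2,$ we
obtain~\eqref{eqn:mult}.

It now suffices to prove that
\begin{equation}
\label{eqn:goal} FT^3D^{2/3}\lesssim\rho^{59/3}.
\end{equation}
Indeed,~\eqref{eqn:mult} and~\eqref{eqn:rho} then give
$N^{11}\lesssim M^6\rho^{128}\lesssim M^{390}N^{-512},$ which is the
assertion of the theorem.

We begin with a bound for the projections of $P.$ If a line of slope
$\lambda\in R$ contains $k$ points of $P$ and $l$ points of
$S\times S,$ then $(k|X_\lambda|)^2$ is at most $l$ times the sum of
$(1_P*1_{P_\lambda})^2$ over the line. Raise this to the power $3/4,$
sum over the lines, and apply H\"older's inequality
and~\eqref{eqn:good1}. This gives
$t^{3/2}\sum k^{3/2}\lesssim MN^3/n,$ that is,
\begin{equation}
\label{eqn:proj} \|\sigma_\lambda(\mu\otimes\mu)\|_{3/2}^3\lesssim
\frac{\rho}{nt}.
\end{equation}

Next let $Y\subset P$ with $|Y|\gtrsim nt,$ and let $\lambda\in R.$
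For $(a,b)\in Y\times P_\lambda,$ let $k(a,b)$ be the number of points
of $Y$ on the line of slope $\lambda$ through $a,$ and let
$$
m(a,b)=(1_Y*1_{P_\lambda})(a+b)\le k(a,b).
$$
Suppose that at least a quarter of the pairs $(a,b)$ have been
selected. Then there are powers of two $m\le k$ such that
$\gtrsim|Y|t$ of the selected pairs satisfy $k\le k(a,b)<2k$ and
$m\le m(a,b)<2m.$ The set $\Omega$ of their sums has
$|\Omega|\gtrsim|Y|t/m.$ It is covered by at most $|Y|/k$ lines of
slope $\lambda,$ each containing fewer than $2k$ points of $Y.$ We
claim that
\begin{equation}
\label{eqn:repeat} F\lesssim\rho T^2
\Bigl(\frac{DN^2k}{|Y|m^2}\Bigr)^3\qquad\text{if }m\ge2.
\end{equation}

To see this, put $\phi=1_{X_\lambda}*1_{-X_\lambda}.$ For $x\ne0$ let
$e(x)$ be the number of pairs of points of $Y$ on these lines with
difference $(x,\lambda x),$ and put $e(0)=0.$ Then
$e\le\psi_\lambda,$ $\|e\|_1\le2k|Y|$ and
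$\langle e,\phi\rangle\ge m(m-1)|\Omega|\gtrsim|Y|tm.$ By the
Cauchy--Schwarz inequality,
$$
\langle\psi_\lambda,\phi^2\rangle\gtrsim|Y|t^2m^2/k.
$$
The right hand side is $\gtrsim nt^3/N\gtrsim N^{-0.35}t^3.$ Since
$[h]_{3/2}\ge|B|^{1/3},$ we have $[f]_3\lesssim N^{2/3},$ and
Lemma~\ref{lem:four}(a) gives
$\|\psi_\lambda''\|_\infty\lesssim N^{-1/2}.$ As
$\|\phi^2\|_1\le8t^3,$ we may replace $\psi_\lambda$ by
$\psi_\lambda'.$ The Fourier transform of $\phi^2$ is non-negative,
so
$$
[\phi^2]_{3/2}^3\le[\phi^2]_1[\phi^2]_2^2=
|X_\lambda|^2E_4^+(X_\lambda)\lesssim t^7/F,
$$
by Lemma~\ref{lem:reg}(c) and~\eqref{eqn:F}. Also, parts (a) and (b)
of that lemma for $B,$ together with~\eqref{eqn:T}, give
$$
[f]_3^{12}\lesssim\frac{N^{12}}{[h]_{3/2}^{12}}\lesssim
\frac{N^{12}(MT)^2}{E^\times(B)^3}\le\frac{N^{12}(MT)^2}{n^3t^6}.
$$
Hence, by~\eqref{eqn:good3},
$$
\Bigl(\frac{|Y|t^2m^2}{k}\Bigr)^3\lesssim
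[\psi_\lambda']_3^3[\phi^2]_{3/2}^3\lesssim
\frac{N^{12}M^2T^2t}{n^4F},
$$
which is~\eqref{eqn:repeat}.

Now fix any $\lambda\in R,$ take $Y=P,$ and select the pairs whose sum
lies in $S'\times S'.$ By the choice of $C$ these are at least a
quarter of all pairs. Denote the resulting $k,m$ by $k_0,m_0,$ and put
$J=Dk_0/m_0^2.$ By~\eqref{eqn:good1} we have
$m_0^2|\Omega|\lesssim N^4/n.$ Hence $m_0\lesssim D$ and $J\gtrsim1.$
Let $\upsilon=\sigma_\lambda(u\otimes u)$ and
$\nu=\sigma_\lambda(\mu\otimes\mu).$ Since $\Omega\subset S'\times S',$
$$
\|\upsilon\|_2^2\ge\frac{k_0|\Omega|^2}{|P|M^4}\gtrsim
\frac{J}{\rho^2nt}.
$$
On the other hand, $\sigma_\lambda$ preserves convolutions. Therefore
$\upsilon\le16\,\nu*\nu$ and
$$
\|\upsilon\|_2^2\le16\langle\upsilon*\tilde\nu,\nu\rangle\le
16\|\sigma_\lambda(w\otimes w)\|_3\|\nu\|_{3/2}.
$$
By~\eqref{eqn:good2} and~\eqref{eqn:proj} we get
$J^3\rho^{-6}M^{-2}\lesssim(MT)^{-2}+M^{-3}.$ The last term is
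negligible by~\eqref{eqn:rho}. Thus
\begin{equation}
\label{eqn:Tbound} T^2\lesssim\rho^6J^{-3}.
\end{equation}

Let $G=\bigcup_{\lambda\in R}P_\lambda,$ so that
$nt\lesssim|G|\le2nt.$ From now on $k(a,b)$ and $m(a,b)$ refer to
$Y=G.$ They are defined for all $a,b\in G,$ with $\lambda$ the slope
of $b.$ We distinguish three cases.

\bigskip

{\bf Case 1:} $m_0\ge2.$

\bigskip

By~\eqref{eqn:repeat} with $Y=P$ and by~\eqref{eqn:Tbound}, we have
$F\lesssim\rho T^2J^3\lesssim\rho^7$ and $T\lesssim\rho^3.$ Since
$E^\times(X_\lambda)\ge|X_\lambda|^4/M,$ we also have $t^2\lesssim FM.$
As $t=DM^2/(\rho N^2),$ this and~\eqref{eqn:rho} give
$D^2\lesssim F\rho\lesssim\rho^8.$ Therefore
$FT^3D^{2/3}\lesssim\rho^{56/3},$ and~\eqref{eqn:goal} holds.

In the remaining cases $m_0=1,$ so that $J\ge D$ and
\begin{equation}
\label{eqn:TD} T\lesssim\rho^3D^{-3/2}.
\end{equation}

\bigskip

{\bf Case 2:} $m_0=1,$ and $m(a,b)\ge2$ for at least a quarter of the
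pairs in $G\times G.$

\bigskip

The same proportion occurs in $G\times P_\lambda$ for some
$\lambda\in R.$ Selecting these pairs we obtain $k,$ $m\ge2$ and
$\Omega\subset S\times S.$ By H\"older's inequality
and~\eqref{eqn:good1},
$$
\frac{nt^4k^2}{m^3}\lesssim\frac{|\Omega|^3}{(|G|/k)^2}\lesssim
\frac{M^4}{n}.
$$
Hence $k/m^2\lesssim\rho,$ and~\eqref{eqn:repeat} gives
$F\lesssim\rho^4T^2D^6.$ By~\eqref{eqn:TD},
$$
FT^3D^{2/3}\lesssim\rho^4T^5D^{20/3}\lesssim\rho^{19},
$$
and~\eqref{eqn:goal} holds again.

\bigskip

{\bf Case 3:} $m_0=1,$ and $m(a,b)\ge2$ for fewer than a quarter of
the pairs in $G\times G.$

\bigskip

At least a quarter of the pairs satisfy $m(a,b)=m(b,a)=1$ and
$k(a,b)\ge k(b,a).$ So, for some $k,$ there is a set $\mathcal E$ of
$\gtrsim|G|^2$ pairs with
$$
m(a,b)=1,\qquad k\le k(a,b)<2k,\qquad k(b,a)<2k.
$$
Let $\mathcal Q$ be the family of lines with slope in $R$ that contain
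at least $k$ points of $G.$ It has at most $q=|G|/k\le2nt$ lines of
each slope. Denote by $\ell_\tau(z)$ the line of slope $\tau$ through
a point $z.$

The equation $a+b=a'+b'$ has at least $|\mathcal E|^2/M^2$ solutions
with $(a,b),(a',b')\in\mathcal E.$ If $\tau$ is the slope of $b',$
then $\ell_\tau(a+b)\in\mathcal Q,$ and $(a,b,\tau)$ determines the
solution because $m(a',b')=1.$ Discard the solutions for which $\tau$
is the slope of $a$ or of $b.$ Since $n\gtrsim N^2/M$ is much larger
than $\rho,$ the remaining triples $(a,b,\tau)$ form a proportion
$\delta\gtrsim1/\rho$ of $G\times G\times R.$

Let $\eta(\ell)=|G\cap\ell|/|G|.$ By~\eqref{eqn:proj}, there is
$H\lesssim D^3\rho/(nt)$ such that $\sum\eta(\ell)^{3/2}\le H^{1/2},$
where the sum is over the lines of any one slope in $R.$ Call $\ell$
heavy if $\eta(\ell)>2H/\delta.$ For each slope in $R$ we then have
\begin{equation}
\label{eqn:heavy} \sum_{\ell\text{ heavy}}\eta(\ell)\le
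(\delta/2)^{1/2},\qquad \sum_{\ell\text{ not heavy}}\eta(\ell)^2
\lesssim\frac{D^3\rho^{3/2}}{nt}.
\end{equation}
So the triples with both $\ell_\tau(a)$ and $\ell_\tau(b)$ heavy form
a proportion at most $\delta/2.$ Interchanging $a$ and $b$ where
necessary, we find a proportion at least $\delta/4$ of triples
$(a,b,\tau)$ such that, with $b=(x,\lambda x),$
\begin{equation}
\label{eqn:cond}
\begin{gathered}
\tau\ne\lambda,\qquad|G\cap\ell_\lambda(a)|<2k,\\
\ell_\tau(a)\text{ is not heavy},\qquad
\ell_\tau\bigl(a+(x,\lambda x)\bigr)\in\mathcal Q.
\end{gathered}
\end{equation}
For $\lambda\in R$ and any $x\in\F,$ let $\Theta^\lambda(x)$ be the
proportion of pairs $(a,\tau)\in G\times R$ that
satisfy~\eqref{eqn:cond}. Then
\begin{equation}
\label{eqn:Theta} \sum_{\lambda\in R}
\langle1_{X_\lambda},\Theta^\lambda\rangle\gtrsim nt/\rho.
\end{equation}

We estimate two norms of $\Theta^\lambda.$ It is an average over
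$\tau$ of functions of the form
$(1_Q*\tilde\eta_1)((1-\lambda/\tau)x),$ the term $\tau=\lambda$ being
zero. Here $|Q|\le q,$ and $\eta_1$ is non-negative and dominated by
the restriction of $\eta$ to the lines of slope $\tau$ that are not
heavy. As $[1_Q*\tilde\eta_1]_1\le q^{1/2}\|\eta_1\|_2,$ we get
from~\eqref{eqn:heavy} that
$$
[\Theta^\lambda]_1^2\lesssim D^3\rho^{3/2}.
$$
Let $j_\ell(z)$ be the number of lines of $\mathcal Q$ through $z$
other than $\ell.$ The Cauchy--Schwarz inequality over $a$ gives
$$
\sum_{\lambda\in R}\|\Theta^\lambda\|_2^2\le
\frac1{n^2}\sum_\ell\eta(\ell)\sum_{z\in\ell}j_\ell(z)^2,
$$
where $\ell$ runs over the lines with slope in $R$ and
$\eta(\ell)<2/q.$ The weights $\eta(\ell)$ have sum at most $n.$ So
the right hand side does not decrease if we keep only the
$\lceil nq/2\rceil$ lines with the largest inner sums and give each of
them the weight $2/q.$ Together with $\mathcal Q$ these make at most
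$2nq\le p$ lines, and at most $n$ of them pass through any point. The
dual form of~\eqref{eqn:triples} yields
$$
\sum_{\lambda\in R}\|\Theta^\lambda\|_2^2\lesssim
\frac{n^2q^2+n^3q}{n^2q}\ll nt.
$$

By H\"older's inequality,
$\langle1_{X_\lambda},\Theta^\lambda\rangle\le
[1_{X_\lambda}]_6[\Theta^\lambda]_1^{2/3}\|\Theta^\lambda\|_2^{1/3}.$
Inserting the last two estimates into~\eqref{eqn:Theta}, we find
$\lambda\in R$ with
$$
\bigl(t/[1_{X_\lambda}]_6\bigr)^6\lesssim D^6\rho^9t.
$$
The function $g_\lambda$ majorizes $1_{X_\lambda},$ and
$[g_\lambda]_{3/2}^6\lesssim\rho T^2t^2$ by~\eqref{eqn:good3}. Hence
Lemma~\ref{lem:reg}(b) for $X_\lambda$ gives
$$
Ft^2\lesssim(D^6\rho^9t)^{2/3}(\rho T^2t^2)^{2/3}.
$$
Finally, by~\eqref{eqn:TD},
$$
FT^3D^{2/3}\lesssim\rho^{20/3}T^{13/3}D^{14/3}\lesssim\rho^{59/3}.
$$
This establishes~\eqref{eqn:goal} in the last case and completes the
proof of Theorem~\ref{thm:main}.

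\section{Proof of Theorem~\ref{thm:zero}}

We use a theorem of Vu, Wood and Wood~\cite[Theorem 1.1]{VWW}. It
states that if $A$ is a finite subset of an integral domain of
characteristic zero and $L$ is a finite set of non-zero elements of
$\mathbb{Z}[A],$ then for infinitely many primes $p$ there is a ring
homomorphism $\mathbb{Z}[A]\to\F$ that sends no element of $L$ to
zero. Take $L=(A-A)\setminus\{0\}$ and $p>|A|^7.$ The image $A_1$ of
$A$ satisfies
$$
|A_1|=|A|,\qquad|A_1+A_1|\le|A+A|,\qquad|A_1A_1|\le|AA|,
$$
and it remains to apply Theorem~\ref{thm:main} to $A_1.$

\end{document}
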